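\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem*{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\IC}{\operatorname{IC}}

\begin{document}

\title[Relative Yangians and the Hodge Filtration]
{Relative Yangians, Intertwining Operators and the Hodge Filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}

\

The simple modules of a relative Yangian $(\End V\otimes U(\mathfrak g))^{\mathfrak g}$ are the multiplicity spaces of the simple Harish-Chandra bimodules. For real central character they carry the Hodge filtration of Schmid and Vilonen, which is defined through mixed Hodge modules and which governs unitarity. We show that this filtration has an elementary description. Its $k$-th step consists of the values at $s=0$ of those polynomials $u(s)$ of degree $\leq k$ which are leading terms of highest weight vectors having no pole for $s>0$. We compute the resulting graded dimensions. They are given by Lusztig's $q$-weight multiplicities and by the Kazhdan-Lusztig polynomials themselves, and reduce at $q=1$ to Joseph's dimension formula.

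The description extends to every connected linear real semisimple group, with the Knapp-Stein operator in place of highest weight vectors. In particular the Hodge numbers of a principal series module are the indices in a Birkhoff factorization of that operator.

\section{Introductory Preliminaries}

All vector spaces are complex. Filtrations are increasing.

\subsection{}\label{1.1}

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ be a semisimple Lie algebra, with roots $\Delta\supset\Delta^+$, weights $P\supset P^+$ and Weyl group $W$. Let $\rho$ (resp. $\rho^\vee$) be the half sum of the positive roots (resp. coroots) and set $w.\mu=w(\mu+\rho)-\rho$. Write $M(\mu)$, $M(\mu)^\vee$, $L(\mu)$ for the Verma module, the dual Verma module and the simple module of highest weight $\mu$. For $\mathfrak g$ modules $M,N$, let $F(M,N)$ be the locally finite part of $\Hom(M,N)$ under the diagonal action.

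Throughout we fix $\lambda\in\mathfrak h^*$ such that $\alpha^\vee(\lambda+\rho)$ is \emph{real and non-negative} for all $\alpha\in\Delta^+$. Let $\Delta_\lambda$ and $W_\lambda$ be its integral root system and integral Weyl group. Given a finite dimensional $\mathfrak g$ module $V$ and $\mu\in\lambda+P$, set
$$S(\mu)=\Hom_{\mathfrak g}(M(\lambda),V\otimes L(\mu)).$$
Joseph \cite[Thm. 1.7]{J} showed that the non-zero $S(\mu)$ are exactly the simple modules of the relative Yangian $(\End V\otimes U(\mathfrak g))^{\mathfrak g}$ with the central character of $M(\lambda)$. Their dimensions are determined \cite[6.7]{J} by the equations
$$\dim V_{\lambda-\mu}=\sum_{\mu'}[M(\mu):L(\mu')]\dim S(\mu'),\eqno{(*)}$$
whose coefficients are the values at $q=1$ of Kazhdan-Lusztig polynomials.

\subsection{}\label{1.2}

The space $S(\mu)$ is the multiplicity space of $V^*$ in the Harish-Chandra bimodule $F(M(\lambda),L(\mu))$, which is simple or zero \cite{BG}. Now Schmid and Vilonen \cite{SV} attached a Hodge filtration to every simple Harish-Chandra module with real infinitesimal character. It is canonical up to a shift of the index. Its importance comes from a theorem of Davis and Vilonen \cite{DV2}: a Hermitian module is unitary if and only if the Cartan involution acts on the successive graded pieces by alternating signs.

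The definition rests on Saito's theory and gives little hint as to which vectors lie in a given step. For tempered modules the filtration is generated by the lowest $K$-type \cite{DV3}, \cite{DV2}. In general the graded \emph{multiplicities} can be found by a recursive deformation to the tempered case \cite{ATV}, \cite{DV1}. Our aim is to describe the subspaces themselves, by linear algebra.

\subsection{}\label{1.3}

Set $\nu=\lambda-\mu$ and let $s$ be an indeterminate. The Verma module $M(\mu+s\rho)$ over $\mathbb C(s)$ is simple. Identify it with $U(\mathfrak n^-)\otimes\mathbb C(s)$. For each $u\in V_\nu\otimes\mathbb C(s)$ there is a unique $\mathfrak n^+$ invariant vector
$$\Psi(u)=u\otimes1+\cdots\in V\otimes M(\mu+s\rho)$$
of weight $\lambda+s\rho$ with leading term $u$. Its coefficients are rational functions of $s$. Define
$$E_kV_\nu=\{u(0)\mid u\in V_\nu[s],\ \deg u\leq k,\ \Psi(u)\text{ has no pole at any real }s>0\}.$$
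This filtration depends on $\mu$, not just on $\nu$. Taking leading terms also embeds $S(\mu)$ in $V_\nu$, and we set $E_kS(\mu)=S(\mu)\cap E_kV_\nu$.

\begin{thm}
The Hodge filtration of $F(M(\lambda),L(\mu))$ can be so indexed that, for every $V$, it induces the filtration $E$ on $S(\mu)$.
\end{thm}

\subsection{}\label{1.4}

Let $h_\mu(q)$ and $d_\mu(q)$ be the Poincar\'e polynomials of $\gr^EV_{\lambda-\mu}$ and of $\gr^ES(\mu)$. Let $\mathfrak m_V^\kappa(q):\kappa\in P^+$ be Lusztig's $q$-analogue of $\dim V_\kappa$. Set
\begin{align*}
m(\mu)&=\#\{(\alpha,j)\in\Delta^+\times\mathbb Z\mid 1\leq j<-\alpha^\vee(\mu+\rho)\},\\
l(\mu)&=\#\{(\alpha,j)\in\Delta^+\times\mathbb Z\mid 1\leq j=-\alpha^\vee(\mu+\rho)\},\\
e(\mu)&=\rho^\vee(\mu)+m(\mu)+l(\mu).
\end{align*}
Let $\mu_0$ be the element of $W_\lambda.\mu$ such that $\mu_0+\rho$ is dominant for $\Delta_\lambda\cap\Delta^+$. For $\mu'\in W_\lambda.\mu$, let $P_{\mu,\mu'}$ be the Kazhdan-Lusztig polynomial $P_{y,w}$ of $W_\lambda$, where $y,w$ are the longest elements with $\mu=y.\mu_0$, $\mu'=w.\mu_0$. Finally let $N_{\mu,\kappa}(q)$ be the polynomial defined in \ref{6.1}. It counts the points in the intersection of two orbits in the affine Grassmannian of the Langlands dual group, and does not depend on $V$.

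\begin{thm}

\

(i) $\displaystyle h_\mu(q)=q^{m(\mu)}\sum_{\kappa\in P^+}q^{\rho^\vee(\kappa-\lambda+\mu)}N_{\mu,\kappa}(q^{-1})\,\mathfrak m_V^\kappa(q)$.

\

(ii) $\displaystyle h_\mu(q)=\sum_{\mu'\in W_\lambda.\mu}q^{e(\mu)-e(\mu')}P_{\mu,\mu'}(q)\,d_{\mu'}(q)$.
\end{thm}

The system (ii) is unitriangular. Thus the theorem gives the Hodge numbers of every simple Harish-Chandra bimodule with real central characters, whether or not these are integral or regular. At $q=1$, (ii) becomes \ref{1.1}$(*)$. If $\lambda$ is integral, then $e$ is constant on $W.\mu$ and the powers of $q$ in (ii) disappear.

\subsection{}\label{1.5}

Theorem \ref{1.3} is not special to complex groups. Let $G_{\mathbb R}$ be a real form of a connected, simply connected complex semisimple group. Every connected linear semisimple group is a quotient of such a group. Let $\mathbf K$ be the complexification of a maximal compact subgroup, let $MAN$ be a minimal parabolic subgroup and let $MA\bar N$ be its opposite. Given a simple $M$ module $\sigma$ and $\eta\in\mathfrak a^*$, let $I(\eta)$ and $I'(\eta)$ be the Harish-Chandra modules obtained from $\sigma\otimes e^\eta$ by normalized induction from $MA\bar N$ and from $MAN$ respectively. In both, the multiplicity space of a simple $\mathbf K$ module $V$ is $H_V:=\Hom_M(V,\sigma)$.

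Assume that $\eta$ is real and dominant. Choose $\varphi\in\mathfrak a^*$ rational and strictly dominant, and let $A(s):I'(\eta+s\varphi)\to I(\eta+s\varphi)$ be the Knapp-Stein integral, which converges for $\operatorname{Re}s>0$. Define
$$E_kH_V=\{u(0)\mid u\in H_V[s],\ \deg u\leq k,\ A(s)^{-1}u(s)\text{ has no pole at any real }s>0\}.$$

\begin{thm}

\

(i) $I(\eta)$ is the module of global sections of a standard mixed Hodge module $j_*\gamma$ with dominant twist. Its Hodge filtration can be so indexed that it induces $E$ on every $H_V$.

\

(ii) Every simple Harish-Chandra module $X$ for $G_{\mathbb R}$ with real infinitesimal character embeds in a layer of the Jantzen filtration of some such $I(\eta)$. For any such embedding, the filtration induced on $X$ by $E$ is the Hodge filtration of $X$.
\end{thm}

\subsection{}\label{1.6}

Let us say where the ingredients come from. For a hypersurface $f=0$, Musta\c t\u a and Popa \cite{MP} recovered the Hodge filtration of a power of $f$ by specializing the parameter in the $V$-filtration. Davis and Yang \cite{DY} treat general mixed Hodge modules from a similar point of view. Proposition \ref{3.3} is a global form of this idea, and we prove it directly. Its fibres away from $s=0$ involve non-dominant twists, and the main work is to identify the resulting family at \emph{every} point of the projective line. For this we use intertwining functors, though only in their unfiltered form. Their relation with the Hodge filtration is studied by Davis and Mason-Brown \cite{DM}.

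Theorem \ref{1.4} relies on a theorem of Ginzburg and Riche \cite{GR}, closely related to \cite{BF}. Hyperbolic restriction was used to obtain the Kazhdan-Lusztig formula in \cite{BFN}, and its variation with an affine cocharacter was used by Patimo \cite{P} to study Kostka-Foulkes polynomials. For other links between relative Yangians and the affine Grassmannian, see \cite{H}.

We do not settle the question raised in \cite[6.3]{J} of a direct criterion for $S(\mu)\neq0$. Solving Theorem \ref{1.4}(ii) for $d_\mu$ still involves signs.

Section 2 contains two uniqueness lemmas for lattices. In Section 3 we deform a standard module together with its Hodge filtration. Section 4 identifies the fibres of this deformation. Theorems \ref{1.3} and \ref{1.5} are proved in Section 5. Theorem \ref{1.4} is proved in Section 6, which uses only \ref{2.4} and the first paragraph of \ref{5.3}.

\section{Lattices}

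\subsection{}\label{2.1}

From here up to \ref{5.2}, $\mathfrak g=\mathfrak k\oplus\mathfrak p$ denotes the complexified Lie algebra of $G_{\mathbb R}$ and $\theta$ its Cartan involution. We retain $\sigma,\eta,\varphi$ from \ref{1.5}, with $\eta$ real but not necessarily dominant.

In the compact picture the modules $I(\eta+s\varphi)$ form a $(\mathfrak g,\mathbf K)$ module $\mathbb I=(\Ind_M^K\sigma)[s]$ over $\mathbb C[s]$. For $c\in\mathbb C$ set $t=s-c$, and for $c=\infty$ set $t=s^{-1}$. In either case set $R_c=\mathbb C[[t]]$.

By a \emph{lattice at} $c$ we mean a $\mathbf K$ stable $R_c$ submodule $\mathbb A$ of $\mathbb I\otimes_{\mathbb C[s]}\mathbb C((t))$ whose multiplicity spaces are finitely generated and of full rank, and which is stable under $\mathfrak g$ if $c$ is finite, and under $s^{-1}\mathfrak g$ if $c=\infty$. Its \emph{reduction} is $\mathbb A/t\mathbb A$. The lattices $t^n\mathbb A:n\in\mathbb Z$ are called \emph{homothetic} to $\mathbb A$. Since $\mathfrak g$ acts on $\mathbb I$ by operators of degree $\leq1$ in $s$, the module $\mathbb I_c:=(\Ind_M^K\sigma)\otimes R_c$ is a lattice for all $c$, including $\infty$.

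Nakayama's lemma will always be applied one multiplicity space at a time.

\subsection{}\label{2.2}

\begin{lemma}
Let $\mathbb A,\mathbb B$ be lattices at $c\in\mathbb C$. Suppose that each reduction has finite length and a unique maximal submodule, with the same simple quotient $J$, and that $J$ occurs just once in $\mathbb B/t\mathbb B$. Then $\mathbb A$ and $\mathbb B$ are homothetic.
\end{lemma}

\begin{proof}
Let $V$ be a $\mathbf K$-type of $J$. The reduction of $\mathbb A$ is generated by its $V$ isotypic component, and hence so is $\mathbb A$. After a homothety we may therefore assume that $\mathbb A\subset\mathbb B$ and $\mathbb A\not\subset t\mathbb B$. The image of $\mathbb A$ in $\mathbb B/t\mathbb B$ is then non-zero, so has $J$ as a quotient. It cannot lie in the maximal submodule, in which $J$ does not occur. Hence $\mathbb A=\mathbb B$.
\end{proof}

\subsection{}\label{2.3}

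\begin{lemma}
Every lattice at $\infty$ is homothetic to $\mathbb I_\infty$.
\end{lemma}

\begin{proof}
Extend $\varphi$ to $\mathfrak p$ by orthogonal projection. For $x\in\mathfrak p$, the element $s^{-1}x$ acts on the reduction $\Ind_M^K\sigma$ as multiplication by the function $k\mapsto\pm\varphi(k^{-1}x)$. Since $\varphi$ is regular, its $\mathbf K$ orbit in $\mathfrak p^*$ is closed, with stabilizer the complexification $\mathbf M$ of $M$. So these functions generate $\mathbb C[\mathbf K/\mathbf M]$. A subspace stable under $\mathbf K$ and under $\mathbb C[\mathbf K/\mathbf M]$ is induced from a submodule of $\sigma$. Thus the reduction of $\mathbb I_\infty$ is simple, and every element of $\mathbb I_\infty\setminus t\mathbb I_\infty$ generates $\mathbb I_\infty$.

Consequently if a lattice $\mathbb B$ meets $t^n\mathbb I_\infty\setminus t^{n+1}\mathbb I_\infty$, it contains $t^n\mathbb I_\infty$. Such integers $n$ are bounded below, as one sees from a single multiplicity space. For the least of them $\mathbb B=t^n\mathbb I_\infty$.
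\end{proof}

\subsection{}\label{2.4}

Let $H$ be a finite dimensional space and let $\mathbb L\subset H[s]$ be a submodule of full rank which agrees with $H[s]$ near $s=0$. Call a basis $\{u_i\}$ of $\mathbb L$ \emph{reduced} if its top coefficients are linearly independent. A basis with least sum of degrees is reduced. For a reduced basis one has $\deg\sum p_iu_i=\max(\deg p_i+\deg u_i)$, for all polynomials $p_i$. So the values at $0$ of the elements of $\mathbb L$ of degree $\leq k$ form the space with basis $\{u_i(0)\mid\deg u_i\leq k\}$.

\

\textbf{Remark.} The integers $-\deg u_i$ are the splitting type of the vector bundle on $\mathbb P^1$ given by $\mathbb L$ on the affine line and by $H$ at infinity. In \ref{1.5} this bundle is glued from two trivial bundles by means of $A(s)$. This is the sense in which the Hodge numbers are the Birkhoff indices of the intertwining operator.

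\section{A Filtered Deformation of a Standard Module}

\subsection{}\label{3.1}

Let $\mathscr B$ be the flag variety. For a weight $\Lambda$ of the abstract Cartan subalgebra, let $\mathscr D_\Lambda$ be the sheaf of twisted differential operators which acts on $\mathscr O(\Lambda-\rho)$ when $\Lambda$ is integral. Dominant weights correspond to line bundles with sections. Assume that $\Lambda$ is real and lies in the closed dominant chamber.

Let $j:Q\to\mathscr B$ be the inclusion of a $\mathbf K$ orbit and $\gamma$ an irreducible $\mathbf K$ equivariant $\Lambda$-twisted flat bundle on $Q$. Then $\gamma$ is unitary, and $j_!\gamma$, $j_{!*}\gamma$, $j_*\gamma$ are twisted complex mixed Hodge modules \cite{SV}, \cite{DV1}. By definition the Hodge filtration on the global sections of such a module $\mathscr M$ is $\Gamma(F_k\mathscr M)$. We need the following facts. For (a)--(c) see \cite{S}, \cite{SS}, \cite{SV}, whilst (d) is \cite[Thm. 5.2]{DV2}.

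\

(a) Morphisms of mixed Hodge modules are strict for $F$. A pure $\mathbf K$ equivariant one is a direct sum of modules $j_{!*}\gamma'$ with shifted filtrations.

(b) The filtered direct image of a mixed Hodge module by a projective morphism is strict, and gives the Hodge filtration of the direct image.

(c) Let $i:Q\to Z$ be an open embedding in a smooth variety whose complement is a normal crossing divisor. Then $F_ki_*\gamma=F_k\mathscr D\cdot\mathscr L$, where $\mathscr L$ is the Deligne extension of $\gamma$ with exponents in $[-1,0)$.

(d) $H^n(\mathscr B,F_k\mathscr M)=0$, for all $n>0$, all $k$ and every mixed Hodge module $\mathscr M$ with twist $\Lambda$.

\subsection{}\label{3.2}

Let $\varphi$ be an integral weight, not necessarily dominant. A \emph{boundary equation} of weight $\varphi$ for $Q$ is a $\mathbf K$ invariant nowhere vanishing section $f$ of $\mathscr O(\varphi)|_Q$ having positive valuation along every arc in $\mathscr B$ whose generic point is in $Q$ and whose closed point is not. Suppose that one is given. Then $\gamma f^s[s]$ is a family of flat bundles with twist $\Lambda+s\varphi$. We filter the $\mathbb C[s]$ algebra $\mathscr D_{\Lambda+s\varphi}$ by giving degree one both to vector fields and to $s$.

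Choose a $\mathbf K$ equivariant projective resolution $\pi:Z\to\bar Q$ which is an isomorphism over $Q$, such that $Z\setminus Q$ has simple normal crossings. Let $\mathscr V\subset i_*\gamma f^s[s]$ be the submodule generated by $\mathscr Lf^s$, filtered by $F_k\mathscr V=F_k\mathscr D_{\Lambda+s\varphi}\cdot\mathscr Lf^s$.

\begin{lemma}

\

(i) Multiplication by $s$ is injective on $\gr\mathscr V$, and $\mathscr V/s\mathscr V$ is $i_*\gamma$ with its Hodge filtration.

(ii) The inclusion of $\mathscr V$ in $i_*\gamma f^s[s]$ is an isomorphism after localization at any $c\notin\mathbb R_{>0}$.

(iii) $\mathscr V/(s-c)\mathscr V\cong i_!\gamma f^c$, for all $c>0$.
\end{lemma}

\begin{proof}
The assertions can be checked locally in the analytic topology, where we may trivialize the twist. The local monodromy is unitary and abelian, so diagonalizable. Thus $\mathscr Lf^s$ is a direct sum of line bundles, each generated by an expression $\prod_{n\leq r}x_n^{a_n+b_ns}$ with $-1\leq a_n<0$ and $b_n>0$. This is annihilated by the commuting operators
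$$x_n\partial_n-a_n-b_ns\quad(n\leq r),\qquad\partial_n\quad(n>r).$$
Their symbols together with $s$ form a regular sequence. Hence $s$ is injective on the associated graded of the quotient of $\mathscr D[s]$ by the left ideal they generate. In particular this quotient has no $\mathbb C[s]$ torsion.

In one variable $\mathscr D/\mathscr D(x\partial-a)$ is the $*$-extension of $x^a$ unless $a$ is an integer $\geq0$. The same holds over a local ring of $\mathbb C[s]$, since $\partial x^{a-n}=(a-n)x^{a-n-1}$. It follows that the above quotient is the corresponding summand of $\mathscr V$, and that (ii) holds. Then (i) follows from \ref{3.1}(c). Finally $\mathscr D/\mathscr D(x\partial-a)$ is the $!$-extension unless $a$ is a negative integer, and $a_n+b_nc>-1$ for $c>0$. Hence (iii).
\end{proof}

\subsection{}\label{3.3}

\begin{prop}
There is a $(\mathfrak g,\mathbf K)$ module $\mathbb M$ over $\mathbb C[s]$, with a $\mathbf K$ stable filtration $F$ for which $s$ and $\mathfrak g$ have degree one, having the following properties.

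\

(i) Each multiplicity space has a finite $\mathbb C[s]$ basis $\{m_n\}$, with degrees $k_n$, such that $F_k$ is spanned by the $s^am_n$ with $a+k_n\leq k$.

(ii) There is a homomorphism $\mathbb M\to\Gamma(j_*\gamma f^s[s])$ which is an isomorphism after localization at any $c\notin\mathbb R_{>0}$. At $s=0$ it carries $F$ onto the Hodge filtration of $\Gamma(j_*\gamma)$.

(iii) $\mathbb M/(s-c)\mathbb M\cong\Gamma(j_!\gamma f^c)$, for all $c>0$.
\end{prop}

\begin{proof}
By Lemma \ref{3.2}(i) the Rees module of $\mathscr V$ is flat over $\mathbb C[s,\hbar]$, where $\hbar$ is the Rees variable. Apply to it the filtered direct image by $\pi$ and then $R\Gamma(\mathscr B,\cdot)$. We obtain a bounded complex $C$ of graded $\mathbb C[s,\hbar]$ modules with $\mathbf K$ action, whose cohomology has gradings bounded below. Both functors commute with derived specialization of $s$ and $\hbar$.

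By Lemma \ref{3.2}(i) and \ref{3.1}(b), the specialization of $C$ at $s=0$ is $\bigoplus_kR\Gamma(F_kj_*\gamma)$. By \ref{3.1}(d) this is the Rees module of $\Gamma(j_*\gamma)$, placed in cohomological degree zero. So the specialization of $C$ at $s=\hbar=0$ is $\gr\Gamma(j_*\gamma)$, again in degree zero. Therefore on each multiplicity space the minimal graded free resolution of $C$ has just one term, which has finite rank and lies in degree zero.

Set $\mathbb M=H^0(C)/(\hbar-1)H^0(C)$, filtered by the images of the graded pieces. Then (i) and the last part of (ii) hold. The remaining assertions follow from Lemma \ref{3.2}(ii),(iii), since the direct image by $\pi$ carries $i_*$ to $j_*$ and $i_!$ to $j_!$.
\end{proof}

\section{Change of Orbit}

The family $\mathbb I$ lives on the open orbit, where its twist need not be dominant. We now move it to an orbit on which Proposition \ref{3.3} applies.

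\subsection{}\label{4.1}

Let $\mathfrak c=\mathfrak t\oplus\mathfrak a$ be a $\theta$ stable Cartan subalgebra containing $\mathfrak a$, with root system $\Phi$. A root $\beta$ is real if $\theta\beta=-\beta$, imaginary if $\theta\beta=\beta$, and complex otherwise. Let $\Lambda_M\in\mathfrak t^*$ be the infinitesimal character of $\sigma$. It is orthogonal to no imaginary root. Set $\Lambda=\Lambda_M+\eta$ and $\Lambda_c=\Lambda+c\varphi$. We make the following hypothesis on $\beta\in\Phi$.
$$\text{If }(\varphi,\beta)>0,\text{ then }(\Lambda,\beta)\geq0\text{ or }(\Lambda,-\theta\beta)\geq0.\eqno{(*)}$$

Choose a real $\tau\in\mathfrak t^*$ orthogonal only to the real roots. For $c\geq0$, let $\Phi_c^+$ be the set of roots $\beta$ for which the first non-zero term of the sequence
$$(\Lambda_c,\beta),\quad(\Lambda_M,\beta),\quad(\tau,\beta),\quad(\varphi,\beta)$$
is positive. It is a positive system for which $\Lambda_c$ is dominant. For large $c$ it is a fixed system $\Phi^+_\infty$.

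\begin{lemma}

\

(i) If $\beta\in\Phi_c^+$ is orthogonal to $\Lambda_c$ and is not real, then $\beta$ is complex and $\theta\beta\in\Phi_c^+$. If $c>0$, no real root is orthogonal to $\Lambda_c$.

(ii) There is a chain of positive systems from $\Phi_0^+$ to $\Phi_\infty^+$, passing through all the $\Phi_c^+$ in order, each step of which replaces a simple root $\alpha$ by $-\alpha$, where $\alpha$ is complex, $(\varphi,\alpha)<0$ and $\theta\alpha$ is positive.
\end{lemma}

\begin{proof}
In (i), $\beta$ cannot be imaginary, and $(\Lambda_c,\theta\beta)=2(\Lambda_M,\beta)\geq0$. If this number is zero, then the signs of $\beta$ and of $\theta\beta$ are both decided by $\tau$, so agree. The last part of (i) follows from $(*)$.

As $c$ increases, a root $\alpha$ can leave $\Phi_c^+$ only if $(\varphi,\alpha)<0$, and it does not return. Join the successive systems by minimal galleries, and let $\alpha$ be a root which is removed. Then $\alpha\in\Phi_0^+$ and $\alpha$ is not imaginary. We claim that $\theta\alpha\in\Phi_0^+$.

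If $(\Lambda,\alpha)=0$, then $\alpha$ is not real, since otherwise its sign would be that of $(\varphi,\alpha)$. So (i) applies. If $(\Lambda,\alpha)>0$, then $(\Lambda,\theta\alpha)\geq0$ by $(*)$. Were $\theta\alpha$ negative, we would have equality, and (i) applied to $-\theta\alpha$ would give $-\alpha\in\Phi_0^+$. This proves the claim. It follows that $\alpha$ is complex. Since $(\varphi,\theta\alpha)>0$, the root $\theta\alpha$ stays positive along the whole chain.
\end{proof}

\subsection{}\label{4.2}

To a positive system we attach the Borel subalgebra spanned by $\mathfrak c$ and the negative root spaces, and then its $\mathbf K$ orbit. This identifies $\mathfrak c$ with the abstract Cartan subalgebra, so $\Lambda$ and $\varphi$ define twists on each orbit of the chain. Let $Q_c$ be the orbit attached to $\Phi_c^+$.

The orbit $Q_\infty$ is open. Replace $\varphi$ by a positive multiple, which merely rescales $s$, so that $\varphi=\psi-\theta\psi$ with $\psi$ integral and strictly dominant for $\Phi^+_\infty$. Then $Q_\infty$ has a boundary equation $f$ of weight $\varphi$, namely the pull-back under $x\mapsto(x,\theta x)$ of the extremal Pl\"ucker coordinate defined by $\psi$ (see \cite[3.5]{BB2}). By the Borel-Weil theorem for $M$, the module $\sigma$ gives a flat bundle $\gamma$ on $Q_\infty$ such that $\Gamma(j_*\gamma f^s[s])=\mathbb I$.

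Consider one step of the chain, from an orbit $Q$ to an orbit $Q'$. Let $p:\mathscr B\to\mathscr B_\alpha$ be the $\mathbb P^1$ fibration defined by $\alpha$. Since $\alpha$ is complex and $\theta\alpha$ is positive, $p^{-1}p(Q)=Q\sqcup Q'$, and $Q$ is a section of this fibration over $p(Q)$.

\begin{lemma}
If $Q'$ has a boundary equation $f'$ of weight $\varphi$, then so has $Q$.
\end{lemma}

\begin{proof}
On a fibre of $p$, the section $f'$ belongs to a line bundle of degree $n=-\alpha^\vee(\varphi)>0$, and has neither zeros nor poles off $Q$. So it vanishes to order $n$ at the point of $Q$. For $x\in\mathscr B$, the sections on the fibre through $x$ which vanish to order $n$ at $x$ form a line. These lines make up the line bundle attached to $\varphi$ by the positive system of $Q$. Thus $f'$ defines an invariant nowhere vanishing section $f$ of that bundle over $Q$.

Let $x$ be an arc leaving $Q$. Its closed point lies outside $p^{-1}p(Q)$, in which $Q$ is closed. Choose an arc $x'$ with $px'=px$ and with a different closed point. Then $x'$ is an arc leaving $Q'$, and the valuation of $f$ along $x$ equals that of $f'$ along $x'$.
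\end{proof}

\subsection{}\label{4.3}

Retain this notation and let $\gamma'$ be an irreducible equivariant flat bundle on $Q'$, with twist defined by $\Lambda$.

\begin{lemma}
There is such a bundle $\gamma$ on $Q$ with the following properties.

\

(i) There is a homomorphism $\Gamma(j_*\gamma f^s[s])\to\Gamma(j'_*\gamma'f'^s[s])$, which is an isomorphism after localization at $c$ unless $\alpha^\vee(\Lambda_c)$ is a negative integer.

(ii) $\Gamma(j_!\gamma f^c)\cong\Gamma(j'_!\gamma'f'^c)$, unless $\alpha^\vee(\Lambda_c)$ is a positive integer.
\end{lemma}

\begin{proof}
For a fixed value of $s$ this is standard (\cite{BB1}, \cite{HMSW}, \cite[Chap. 3]{M}). The intertwining functor $I_\alpha$ preserves $R\Gamma$ provided that the twist of its source does not take a negative integer value on the simple coroot. It carries $j_*\gamma$ to $j'_*\gamma'$. Its inverse is its conjugate by duality, so it also carries $j'_!\gamma'$ to $j_!\gamma$. This gives (ii).

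We recall the construction in (i), to see that it works over $\mathbb C[s]$. Both sheaves are direct images of equivariant modules on $p^{-1}p(Q)$. The inclusion of this subvariety is the base change of $p(Q)\to\mathscr B_\alpha$, and the two sheaves of twisted operators have the same image under $p_*$. So both modules of sections are obtained by applying one and the same functor to the sections over a single fibre of $p$, regarded as a module for the corresponding Levi subalgebra and for the stabilizer of the fibre in $\mathbf K$.

For $Q'$ the latter are the sections over an affine line, which form a dual Verma module. For $Q$ they are supported at the remaining point, and form a Verma module. We choose $\gamma$ so that the highest weight spaces agree. The highest weight takes the value $-\alpha^\vee(\Lambda_s)-1$ on the coroot. The canonical map from the Verma module to its dual is defined over $\mathbb C[s]$, and is invertible wherever this value is not an integer $\geq0$. Hence (i).
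\end{proof}

\subsection{}\label{4.4}

Starting from $Q_\infty$ and going down the chain, we obtain a pair $(\gamma,f)$ on each orbit. Let $j^c$ be the inclusion of $Q_c$.

\begin{lemma}
Assume that $c>0$, or that $c=0$ and there are no real roots. Then $J_c:=\Gamma(j^c_{!*}\gamma f^c)$ is simple. It is the socle of $\Gamma(j^c_*\gamma f^c)\cong I(\eta+c\varphi)$, and the quotient of $\Gamma(j^c_!\gamma f^c)$ by its unique maximal submodule. It occurs once in each.
\end{lemma}

\begin{proof}
A root $\alpha$ removed after $\Phi_c^+$ satisfies $\alpha^\vee(\Lambda_c)\geq0$. So Lemma \ref{4.3}(i) gives the stated isomorphism.

The twist on $Q_c$ is dominant. Hence $\Gamma$ is an exact quotient functor, and it is enough to show that $J_c\neq0$. If a simple module with real dominant twist has no sections, then it is killed by $p_*$ for some simple root $\alpha$ orthogonal to the twist, and so its support is a union of fibres of $p$ (\cite{K}, \cite[Chap. 3]{M}). By Lemma \ref{4.1}(i), such an $\alpha$ is complex with $\theta\alpha$ positive. Then $p$ is injective on $Q_c$, so the closure of $Q_c$ is not a union of fibres.
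\end{proof}

\section{Proof of Theorems \ref{1.3} and \ref{1.5}}

\subsection{}\label{5.1}

We continue to assume \ref{4.1}$(*)$. Suppose that for each $c>0$ we are given a lattice $\mathbb L_c\subset\mathbb I_c$, not contained in $t\mathbb I_c$, whose reduction has finite length and a unique maximal submodule, with quotient $J_c$. Set
$$\mathbb L=\{u\in\mathbb I\mid u\in\mathbb L_c,\text{ for all }c>0\}.$$

\begin{prop}
One has $\Gamma(j^0_*\gamma)\cong I(\eta)$. Up to a shift of the index, the $k$-th step of its Hodge filtration is $\{u(0)\mid u\in\mathbb L,\ \deg u\leq k\}$.
\end{prop}

\begin{proof}
The twist on $Q_0$ is dominant at $s=0$. So Proposition \ref{3.3} gives a filtered module $\mathbb M$, and Lemma \ref{4.3}(i) gives a homomorphism $\mathbb M\to\mathbb I$. We examine it at each point of $\mathbb P^1$.

Take $c\in\mathbb C\setminus\mathbb R_{>0}$. Every root $\alpha$ removed in the chain satisfies $\alpha^\vee(\Lambda)\geq0$ and $\alpha^\vee(\varphi)<0$. So $\alpha^\vee(\Lambda_c)$ is not a negative integer, and our homomorphism is an isomorphism at $c$. For $c=0$ this gives the first assertion. Since $\mathbb M$ is free, we may regard it as a submodule of $\mathbb I$. Its completions $\mathbb M_c$ are lattices.

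Take $c>0$. The roots removed before $\Phi_c^+$ satisfy $\alpha^\vee(\Lambda_c)\leq0$. By Proposition \ref{3.3}(iii) and Lemma \ref{4.3}(ii), the reduction of $\mathbb M_c$ is $\Gamma(j^c_!\gamma f^c)$. By Lemmas \ref{4.4} and \ref{2.2}, $\mathbb M_c=t^{n_c}\mathbb L_c$ for some integer $n_c$. Since $\mathbb M_c\subset\mathbb I_c$ and $\mathbb L_c\not\subset t\mathbb I_c$, we have $n_c\geq0$. On a given non-zero multiplicity space $\mathbb M$ has finite codimension in $\mathbb I$, so almost all $n_c$ vanish. We conclude that
$$\mathbb M=b(s)\mathbb L,\quad\text{where }b(s)=\prod_{c>0}(s-c)^{n_c}.$$

Finally let $\mathbb M_\infty$ be the $R_\infty$ span of the spaces $s^{-k}F_k\mathbb M$. By Proposition \ref{3.3}(i) it is a lattice at $\infty$, and $F_k\mathbb M=\mathbb M\cap s^k\mathbb M_\infty$. By Lemma \ref{2.3} there is an integer $k_0$, the same for all $\mathbf K$-types, such that $F_k\mathbb M$ consists of the elements of $\mathbb M$ of degree $\leq k+k_0$. Since $b(0)\neq0$, Proposition \ref{3.3}(ii) completes the proof.
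\end{proof}

\subsection{}\label{5.2}

Let us prove Theorem \ref{1.5}. Since $(\Lambda,\beta)+(\Lambda,-\theta\beta)=2(\eta,\beta)$ and $\eta$ is dominant, \ref{4.1}$(*)$ holds. For $c>0$ the parameter $\eta+c\varphi$ is strictly dominant. By the theorem of Langlands \cite[Chap. VII]{Kn}, $A(s)$ is holomorphic at $c$, and $I'(\eta+c\varphi)$ has a unique maximal submodule, which is the kernel of $A(c)$. The image of $A(c)$ is a simple submodule of $I(\eta+c\varphi)$, so is $J_c$. Moreover $A(s)$ is generically invertible on each multiplicity space. Thus we may take $\mathbb L_c$ to be the image under $A(s)$ of the completion at $c$ of the family $I'(\eta+s\varphi)$. Then (i) is Proposition \ref{5.1}.

By the subquotient theorem, $X$ is a composition factor of some $I(\eta)$ with $\eta$ real. Conjugation of $(\sigma,\eta)$ by the restricted Weyl group preserves composition factors, so we may take $\eta$ dominant. The Jantzen filtration defined by $f$ is the weight filtration of $j^0_*\gamma$ (\cite{BB2}, \cite{DV1}). By \ref{3.1}(a),(d), each of its layers in $I(\eta)$, with the induced filtration, is a direct sum of simple modules carrying shifts of their Hodge filtrations. An embedding of $X$ in such a sum has scalar components, and so induces on $X$ a shift of its Hodge filtration. Hence (ii).

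\subsection{}\label{5.3}

Return to the notation of \ref{1.1} and \ref{1.3}. For $c\geq0$ the module $M(\lambda+c\rho)$ is projective in the $\mathscr O$ category. So $\Hom_{\mathfrak g}(M(\lambda+c\rho),V\otimes M(\mu+c\rho))$ has the generic dimension $\dim V_\nu$ \cite[6.1]{J}. The linear equations which define this space therefore have constant rank near that parameter. Consequently \emph{the formation of highest weight vectors in a family commutes with specialization at $s=c$, for all $c\geq0$}. By projectivity again, the leading terms of the highest weight vectors at $s=0$ make up exactly $S(\mu)$.

To prove Theorem \ref{1.3}, apply \ref{5.1} to $\mathfrak g\times\mathfrak g$, with $\theta$ exchanging the factors. The bimodule $F(M(\lambda+s\rho),M(\mu+s\rho)^\vee)$ is the $\mathbf K$ finite part of the module coinduced from the character $(\mu+s\rho,-\lambda-s\rho)$ of $(\mathfrak h\oplus\mathfrak n^-)\times(\mathfrak h\oplus\mathfrak n^+)$. So it is the family $\mathbb I$ with
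$$\Lambda=(\mu+\rho,-\lambda-\rho),\qquad\varphi=(\rho,-\rho).$$
Frobenius reciprocity identifies the multiplicity space of $V^*$ with $V_\nu[s]$, by taking leading terms. The roots positive on $\varphi$ are $(\alpha,0)$ and $(0,-\alpha)$, for $\alpha\in\Delta^+$, and $-\theta$ exchanges them. Thus \ref{4.1}$(*)$ follows from our hypothesis on $\lambda$.

For $c>0$, let $\mathbb L_c$ be the image in $\mathbb I_c$ of $F(M(\lambda+s\rho),M(\mu+s\rho))$, formed over $R_c$. Its multiplicity space consists of those $u$ for which $\Psi(u)$ has no pole at $c$. By the first paragraph its reduction is $F(M(\lambda+c\rho),M(\mu+c\rho))$. Since $\lambda+c\rho$ is dominant and regular, $F(M(\lambda+c\rho),\cdot)$ is an equivalence of categories \cite{BG}. So this reduction has a unique maximal submodule, and maps onto the socle $J_c$ of $\mathbb I_c/t\mathbb I_c$. Hence Proposition \ref{5.1} applies, and the Hodge filtration of $\Gamma(j^0_*\gamma)$ induces $E$ on every $V_\nu$.

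There are no real roots. If $F(M(\lambda),L(\mu))$ is non-zero, it is a simple submodule of $\Gamma(j^0_*\gamma)$, and so equals $\Gamma(j^0_{!*}\gamma)$ by Lemma \ref{4.4}. By \ref{3.1}(a) its Hodge filtration is the induced one. This proves Theorem \ref{1.3}.

\

\textbf{Example.} Take $\mathfrak g=\mathfrak{sl}(2)$, with weights identified with numbers so that $\rho=1$. Let $V$ be simple of highest weight $\nu+2n$, with $V_\nu\neq0$. For constant $u\neq0$, the vector $\Psi(u)$ has simple poles exactly at $\mu+s=0,1,\ldots,n-1$. So the Hodge degree of $V_\nu$ is the number of these integers which exceed $\mu$.

\section{Graded Dimensions and Kazhdan-Lusztig Polynomials}

\subsection{}\label{6.1}

Let $\check{\mathbf G}\supset\check{\mathbf T}$ be the adjoint group dual to $\mathfrak g$ and its maximal torus. Let $\Gr=\check{\mathbf G}((z))/\check{\mathbf G}[[z]]$, with $\check{\mathbf G}[[z]]$ orbits $\Gr_\kappa:\kappa\in P^+$ and torus fixed points $z^\nu:\nu\in P$. Let $\IC_V$ be the perverse sheaf attached to $V$ by the geometric Satake equivalence. The torus $\mathbf A=\check{\mathbf T}\times\mathbb C^*$ acts, the second factor by loop rotation, and has Lie algebra $\mathfrak h^*\times\mathbb C$. The root subgroup $U_{\alpha,k}$ has weight $\alpha^\vee(x)+k\hbar$ at $(x,\hbar)$. Set
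$$\xi_s=(-\lambda-\rho-s\rho,1),\qquad\xi_\infty=(-\rho,0).$$
With $\nu=\lambda-\mu$ as before, the root subgroups which move $z^\nu$ are the $U_{-\alpha,-\alpha^\vee(\nu)-j}$ with $\alpha\in\Delta$ and $j\geq1$. Their weights at $\xi_s$ are
$$\alpha^\vee(\mu+\rho+s\rho)-j.\eqno{(*)}$$

Attracting sets will always correspond to positive weights. Choose $\epsilon>0$ so small that no root subgroup has weight zero at $\xi_s$ for $0<s\leq\epsilon$. Let $X_\mu$ and $T_\nu$ be the attracting sets of $z^\nu$ for $\xi_\epsilon$ and for $\xi_\infty$. The first is an orbit of an Iwahori subgroup depending only on $\lambda$, and the second is a semi-infinite orbit. Define $N_{\mu,\kappa}(q)$ to be the number of $\mathbb F_q$ points of $X_\mu\cap\Gr_\kappa$. It is a polynomial, being a structure constant of the spherical module for the affine Hecke algebra.

For a locally closed $\mathbf A$ stable subset $a:X\to\Gr$, write $\mathbb H(X)=H^*_{\mathbf A}(X,a^!\IC_V)$. We use the following results.

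\

(a) (Ginzburg-Riche \cite[Sect. 2]{GR}.) One has $\mathbb H(T_\nu)=V_\nu\otimes\mathbb C[\mathfrak h^*\times\mathbb C]$, with $V_\nu$ in degree $2\rho^\vee(\nu)$. The module $\mathbb H(\{z^\nu\})$ is free and embeds in $\mathbb H(T_\nu)$. At $\hbar=1$ its image consists of the leading terms of the $\mathfrak n^+$ invariant vectors of weight $-x-\rho$ in $V\otimes M(-x-\rho-\nu)$ which are polynomial in $x$. (We have turned the right modules of \cite{GR} into left modules by the antipode.)

(b) (Braden \cite{B}.) Hyperbolic restriction preserves purity. A real element of the Lie algebra of $\mathbf A$ may be replaced here by a cocharacter with the same attracting sets. In particular $H^*(X_\mu,a^!\IC_V)$ is pure, and so $\mathbb H(X_\mu)$ is the free module on it.

(c) (Localization.) The map $\mathbb H(X^\xi)\to\mathbb H(X)$ is an isomorphism near the point $\xi$, where $X^\xi$ is the zero set of the vector field $\xi$.

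\subsection{}\label{6.2}

By (c), the modules $\mathbb H(\{z^\nu\})$, $\mathbb H(X_\mu)$ and $\mathbb H(T_\nu)$ agree near $\xi_\infty$, and near $\xi_s$ for generic $s$. So restriction to the line $s\mapsto\xi_s$ makes $\mathbb H(X_\mu)$ into a $\mathbb C[s]$ submodule $\mathbb H$ of $V_\nu\otimes\mathbb C(s)$. Let $\mathbb L\subset V_\nu[s]$ be the module of those $u$ for which $\Psi(u)$ has no pole at any $c>0$.

\begin{lemma}
There is a polynomial $b$ of degree $m(\mu)$, with $b(0)\neq0$, such that $\mathbb L=b\,\mathbb H$. A homogeneous basis of $\mathbb H(X_\mu)$ with degrees $i_n$, when restricted to the line and multiplied by $b$, is a reduced basis of $\mathbb L$ with degrees $i_n/2-\rho^\vee(\nu)+m(\mu)$.
\end{lemma}

\begin{proof}
If $c$ is not real, then $z^\nu$ is the only zero of $\xi_c$ in $X_\mu$ and in $T_\nu$. If $c$ is real, then $\xi_\epsilon$ acts on the zero set of $\xi_c$ as $(\epsilon-c)\xi_\infty$. So for $c\notin\mathbb R_{>0}$ the sets $X_\mu$ and $T_\nu$ contain the same zeros of $\xi_c$, and $\mathbb H$ agrees with $V_\nu[s]$ at $c$.

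Take $c>0$. The same observation shows that $X_\mu^{\xi_c}$ is the orbit of $z^\nu$ under the group generated by those $U_{\alpha,k}$ of weight zero with $\alpha\in\Delta^+$. (For $c\leq\epsilon$ there are none.) Here $k=\alpha^\vee(\lambda+\rho+c\rho)>0$, so this group lies in $\check{\mathbf G}[[z]]$. Thus the orbit is an affine space along which the $!$-restriction of $\IC_V$ is constant. By \ref{6.1}$(*)$ its dimension is
$$r_c=\#\{\alpha\in\Delta^+\mid-\alpha^\vee(\mu+\rho+c\rho)\text{ is a positive integer}\}.$$
The image of $\mathbb H(\{z^\nu\})$ in $\mathbb H(X_\mu^{\xi_c})$ is the multiple of the latter by the Euler class of this affine space. On our line that class is a non-zero multiple of $(s-c)^{r_c}$. By \ref{6.1}(a) and the first paragraph of \ref{5.3}, the restriction of $\mathbb H(\{z^\nu\})$ agrees with $\mathbb L$ at $c$. Hence $\mathbb L=b\,\mathbb H$ with $b=\prod_{c>0}(s-c)^{r_c}$, and $\sum_{c>0}r_c=m(\mu)$.

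A basis element of degree $i_n$ is a homogeneous rational function on $\mathfrak h^*\times\mathbb C$ of degree $i_n/2-\rho^\vee(\nu)$, with values in $V_\nu$. These functions are regular at $\xi_\infty$, where their values form a basis of $V_\nu$. This gives the last assertion.
\end{proof}

\subsection{}\label{6.3}

By Lemma \ref{6.2} and \ref{2.4}, $E$ is the filtration of the fibre of $\mathbb H(X_\mu)$ at $\xi_0$ by cohomological degree, and
$$h_\mu(q)=q^{m(\mu)-\rho^\vee(\nu)}\sum_i\dim H^i(X_\mu,a^!\IC_V)\,q^{i/2}.\eqno{(*)}$$
The $i$-th group here is dual to $H_c^{-i}(X_\mu,\IC_V)$. These groups are pure, and by Lemma \ref{6.2} they occur in degrees of one parity. So their dimensions can be read off from the weight polynomial, which is additive over the strata $X_\mu\cap\Gr_\kappa$. The stalk of $\IC_V$ along $\Gr_\kappa$ is pure, with $\sum_i\dim\mathscr H^i\,q^{i/2}=q^{-\rho^\vee(\kappa)}\mathfrak m_V^\kappa(q^{-1})$ (\cite{L}, \cite{Ka}). Therefore
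$$\sum_i\dim H_c^i(X_\mu,\IC_V)\,q^{i/2}=\sum_\kappa N_{\mu,\kappa}(q)\,q^{-\rho^\vee(\kappa)}\mathfrak m_V^\kappa(q^{-1}).$$
Replacing $q$ by $q^{-1}$ and substituting in $(*)$ gives Theorem \ref{1.4}(i).

\subsection{}\label{6.4}

It remains to prove Theorem \ref{1.4}(ii). Let $Y$ be the component of the zero set of $\xi_0$ which contains $z^\nu$. It is a partial flag variety for the reductive group generated by $\check{\mathbf T}$ and the root subgroups of weight zero. This group has Weyl group $W_\lambda$, and the torus fixed points of $Y$ are the $z^{\lambda-\mu'}:\mu'\in W_\lambda.\mu$. Its Borel subgroup defined by $\Delta^+$ lies in $\check{\mathbf G}[[z]]$, by our hypothesis on $\lambda$. By \ref{6.1}$(*)$ the Schubert cell $C_{\mu'}$ through $z^{\lambda-\mu'}$ has dimension $l(\mu')$. Let $a_\mu:C^-_\mu\to Y$ be the opposite cell through $z^\nu$.

Let $\iota:Y^+\to\Gr$ be the attracting set of $Y$ for $\xi_0$, and $r:Y^+\to Y$ the retraction. The complex $r_*\iota^!\IC_V$ is equivariant for $\mathbf A$ and for the above Borel subgroup. By \ref{6.1}(b) it is pure. Hence
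$$r_*\iota^!\IC_V\cong\bigoplus_{\mu'}\IC(\bar C_{\mu'})\otimes G_{\mu'}$$
equivariantly, for certain graded spaces $G_{\mu'}$. Since $X_\mu=r^{-1}(C_\mu^-)$, base change gives
$$\mathbb H(X_\mu)=\bigoplus_{\mu'}H^*_{\mathbf A}(C_\mu^-,a_\mu^!\IC(\bar C_{\mu'}))\otimes G_{\mu'}.\eqno{(*)}$$
The cell $C_\mu^-$ is a contracting transversal slice of codimension $l(\mu)$. So the generators of the first factor have Poincar\'e polynomial $q^{l(\mu)-l(\mu')/2}P_{\mu,\mu'}(q)$, where degree $i$ is counted by $q^{i/2}$. Let $g_{\mu'}(q)$ be the Poincar\'e polynomial of $G_{\mu'}$, with the same convention. By \ref{6.3}$(*)$,
$$h_\mu(q)=q^{m(\mu)-\rho^\vee(\lambda-\mu)}\sum_{\mu'}q^{l(\mu)-l(\mu')/2}P_{\mu,\mu'}(q)\,g_{\mu'}(q).\eqno{(**)}$$

We now locate $S(\mu)$ in the fibre of $(*)$ at $\xi_0$. By \ref{6.1}(a) and the first paragraph of \ref{5.3}, it is the image of $\mathbb H(\{z^\nu\})$. By \ref{6.1}(c) we may replace this module by $\mathbb H(r^{-1}(z^\nu))$, which is the equivariant costalk of $r_*\iota^!\IC_V$ at $z^\nu$. Its map to $\mathbb H(X_\mu)$ respects the decomposition $(*)$.

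On the summand $\mu'=\mu$ this map is an isomorphism. If $\mu'\neq\mu$, the costalk of $\IC(\bar C_{\mu'})$ at $z^\nu$ lies in degrees $>l(\mu)$, whilst $H^*(C_\mu^-,a_\mu^!\IC(\bar C_{\mu'}))$ lies in degrees $<l(\mu)$. So the matrix entries of the equivariant map are homogeneous polynomials of positive degree. They are pulled back from the Lie algebra of the quotient of $\mathbf A$ which acts faithfully on $Y$, and therefore vanish at $\xi_0$.

Thus $S(\mu)$ is the fibre of the summand $\mu'=\mu$. The filtration by degree is compatible with the direct sum $(*)$, and so
$$d_\mu(q)=q^{m(\mu)-\rho^\vee(\lambda-\mu)+l(\mu)/2}g_\mu(q).$$
The variety $Y$ and the spaces $G_{\mu'}$ depend only on the orbit $W_\lambda.\mu$. So the same formula holds with any $\mu'$ in place of $\mu$. Substituting it in $(**)$ gives Theorem \ref{1.4}(ii).

\

\textbf{Remark.} Take $\lambda=-\rho$ and $\nu\in P^+$. Then $X_\mu$ is an affine space of dimension $m(\mu)$ contained in $\Gr_\nu$, and Theorem \ref{1.4}(i) reads $h_\mu(q)=\mathfrak m_V^\nu(q)$. For $\nu=0$ the degrees of a reduced basis of $\mathbb L$ are thus Kostant's generalized exponents of $V$.

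\end{document}
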